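\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\title{Tight Hardness of Linear Classification from Satisfiability}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Tight Hardness of Linear Classification from Satisfiability}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Computational geometry}
\keywords{halfspace discrepancy, linear classification, fine-grained complexity}

\usepackage{amsmath,amsthm,amssymb,mathtools,xspace}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MaxH}{\textup{\textsc{MaxHalfspace}}\xspace}
\newcommand{\MaxSat}{\textup{\textsc{Max-Sat}}\xspace}
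\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dec}{dec}

\begin{document}
\maketitle

\begin{abstract}
The Maximum Halfspace Discrepancy problem asks for a linear classifier with the fewest mistakes on $n$ labeled points. In fixed dimension $d\ge 2$ it can be solved in time $O(n^d)$, and up to error $\eps n$ in time $O(n)+\tilde O(1/\eps^d)$. Munteanu, Omlor, and Phillips showed that the exponent $d$ is optimal under the Affine Degeneracy conjecture. From non-geometric assumptions, only an exponent of about $d/2$ was known.

We obtain the optimal exponent $d$, for both problems and every $d\geq 2$, from the hypothesis that satisfiability of general CNF formulas has no exponential speedup over exhaustive search. This hypothesis is not affected by the recent algorithms for $3$-Sum, hypercliques, and bounded-width satisfiability. The reduction preserves exponents: an $O(n^a)$ algorithm in dimension $d$ solves Max-SAT with $m$ variables and $M$ clauses in time $2^{(a/d+\eta)m}\poly(M)$ for every $\eta>0$. It also gives the optimal exponents for balls, for polynomial classifiers, and for Tukey depth. The proof stores an assignment in the residues of $d$ algebraic integers taken from a class field tower.
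\end{abstract}

\section{Introduction}\label{sec:intro}

\subparagraph{Linear Classification.}
Let $R$ and $B$ be disjoint sets of red and blue points in $\R^d$, with $n$ points in total. The \emph{discrepancy} of a set $h\subseteq\R^d$ is
\[
\phi(h)=\phi_{R,B}(h)=|h\cap R|-|h\cap B|.
\]
The classifier that answers ``red'' exactly on $h$ makes $|R|-\phi(h)$ mistakes. Training a linear classifier under the $0/1$ loss is therefore the first of the following two problems.
\begin{itemize}
\item \MaxH: find a closed halfspace $h^*$ that maximizes $\phi$.
\item $\eps$-\MaxH: find a closed halfspace $\hat h$ with $\phi(\hat h)\ge\phi(h^*)-\eps n$.
\end{itemize}
Throughout, $d\geq2$ is a constant. The first problem can be solved in time $O(n^d)$~\cite{DEM96}, and the second in time $O(n+\eps^{-d}\log^4\frac1\eps)$~\cite{MP21}. The question is whether the exponent $d$ can be lowered.

\subparagraph{Conditional Hardness.}
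Munteanu, Omlor, and Phillips~\cite{MOP26} gave two conditional answers. The exponent is at least $\lceil (d+1)/2\rceil$ under the $(d+1)$-\textsc{Sum} conjecture; see also~\cite{PPR26}. It is at least $d$ under the Affine Degeneracy conjecture, which says that detecting $d+1$ points on a common hyperplane takes time $n^{d-o(1)}$. The second bound is tight, but it assumes the exponent $d$ for a closely related problem in the same dimension.

Several assumptions in this area have since failed. The $3$-\textsc{Sum} conjecture is false~\cite{AV26}, and so is the integer $k$-\textsc{Sum} conjecture for every odd $k$~\cite{CIMY26}. Even values of $k$ give only the exponent $\lceil d/2\rceil$, which is trivial in the plane. Fischer~\cite{Fis26a} recovered a quadratic bound for the maximum depth of halfplanes from the $k$-AP hypothesis, but that hypothesis was then refuted along with the hyperclique hypothesis~\cite{Fis26b,ALPPW26}. Moreover, the subexponential algorithms announced in~\cite{Cla26,Ope26b} refute the Exponential Time Hypothesis, and hence its strong version for formulas of bounded width.

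We start from formulas of \emph{unbounded} width. The following hypothesis appears, for example, in~\cite[Section~1]{CDL16}.

\begin{conjecture}[CNF-SETH]\label{con:cnf}
There is no $c>0$ for which a bounded-error randomized algorithm decides satisfiability of CNF formulas with $m$ variables and $M$ clauses in time $2^{(1-c)m}M^{O(1)}$.
\end{conjecture}

To our knowledge this conjecture is open; see the discussion in~\cite[Section~1.2]{MIT26}. On formulas of length $L$, the new satisfiability algorithms take time about $2^{O(L/\sqrt{\log L})}$. This beats $2^m$ only for nearly linear $L$, and the sparsification lemma does not apply to unbounded width.

A weaker assumption suffices for us. In \MaxSat, the task is to compute the largest number $\opt(\Phi)$ of clauses of a CNF formula $\Phi$ that one assignment can satisfy.

\begin{conjecture}[Max-SAT conjecture]\label{con:max}
There is no $c>0$ for which a bounded-error randomized algorithm solves \MaxSat in time $2^{(1-c)m}M^{O(1)}$.
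\end{conjecture}

\subsection{Our Results}
Our reduction is deterministic, and its output has coordinates of $O(\log n)$ bits. The lower bounds thus hold on the word RAM, and on the real RAM if the conjecture is assumed there.

\subparagraph{Satisfiability Hardness.}
The main result matches both upper bounds in the exponent.

\begin{theorem}[informal version of \Cref{cor:tight}]\label{thm:intro}
Assume CNF-SETH, or only the Max-SAT conjecture. For every $d\ge2$ and $c>0$, no algorithm solves
\begin{itemize}
\item \MaxH in time $O(n^{d-c})$, or
\item $\eps$-\MaxH in time $O(n+1/\eps^{d-c})$.
\end{itemize}
The second statement persists if $\eps=n^{-\alpha}$ for any fixed rational $\alpha\in(1/d,1]$.
\end{theorem}

For $\alpha\le 1/d$ the known algorithm takes near-linear time, so the whole polynomial range of $\eps$ is covered. The bound $1/\eps^{d-o(1)}$ also holds for proper agnostic learning of halfspaces.

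\subparagraph{Transfer of Exponents.}
Behind \Cref{thm:intro} is an unconditional statement. It would remain informative if both conjectures failed by a small margin.

\begin{theorem}[informal version of \Cref{thm:main}]
Suppose that \MaxH in some dimension $d\geq2$ can be solved in time $O(n^a)$, where $a\ge1$. Then for every $\eta>0$, \MaxSat can be solved in time $2^{(a/d+\eta)m}M^{O(1)}$.
\end{theorem}

For instance, the $k$-Clique hypothesis alone gives $a\ge\omega d/3\ge 2d/3$, where $\omega$ is the exponent of matrix multiplication (\Cref{cor:clique}). This already exceeds $\lceil(d+1)/2\rceil$ for all $d\ge7$.

We do not resolve the Affine Degeneracy conjecture, and we know of no implication between it and \Cref{con:max}. Together with~\cite{MOP26}, our result shows that an $O(n^{d-c})$ algorithm would have to refute both.

\subsubsection{Technical Overview}

\paragraph*{Reading an Assignment from a Hyperplane}
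A tight reduction must encode $2^m$ assignments with about $2^{m/d}$ points. So each of the $d$ degrees of freedom of a hyperplane has to carry $m/d$ bits, and none is left for auxiliary gadgets. The difficulty is to check a clause whose variables are spread over all $d$ of them.

We place the points on vertical lines above the curve $(t,t^2,\dots,t^{d-1})$. A non-vertical hyperplane meets the line at $t$ at height $P(t)$, where $P$ is a polynomial of degree less than $d$. It is determined by its values at $d$ fixed integers $\tau_1,\dots,\tau_d$. Suppose for now that $P$ has integer coefficients. Split the variables into blocks, give each block its own prime $p$, and store the block as the residue of one of the values $P(\tau_j)$ modulo $p$. We then use the implication
\[
t\equiv\tau_j \pmod p\quad\Longrightarrow\quad P(t)\equiv P(\tau_j)\pmod p .
\]
For a clause that touches few blocks, the Chinese remainder theorem gives a small $t$ that satisfies the congruence on the left for all of these blocks at once. The single number $P(t)$ then determines whether the clause holds. Since $t$ is small, $P(t)$ has not many more than $2^{m/d}$ possible values. We surround each satisfying value by a red and a blue point, so that a hyperplane gains one unit of discrepancy by passing between them.

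\paragraph*{From Integers to Number Fields}
Storing $m$ bits in this way needs primes of about $\log m$ bits. Each variable of a clause may then enlarge $t$ by a factor $m^{\Theta(1)}$, so we can afford only clauses of width $o(m/\log m)$. That is not enough. \Cref{con:cnf} allows exponentially many clauses, and for such formulas width reduction only reaches width $\gamma m$ for a small constant $\gamma$.

We therefore replace $\Z$ by a ring of real algebraic integers of degree $k=\Theta(m)$, in which one constant prime $p$ splits into $k$ prime ideals. Blocks now have constant size. Class field towers supply such rings with discriminant $2^{O(k)}$, where the constant does not depend on $p$. As a result, Chinese remaindering loses only a factor $2^{O(k)}$, which is at most $2^{\eta m}$ when $p$ is large. The towers are not explicit, but we show that exhaustive search finds a suitable ring in time $2^{O(k)}$.

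\subsection{Implications Beyond Machine Learning}
The reduction needs only a curve along which the boundary of a range has $d$ independent degrees of freedom. Under \Cref{con:max} it gives the following bounds (\Cref{cor:tight,cor:more}).
\begin{itemize}
\item \textbf{Scanning with balls.} Maximizing $\phi$ over balls in $\R^s$, $s\ge2$, takes time $n^{s+1-o(1)}$, and the approximate version takes time $1/\eps^{s+1-o(1)}$. In particular, the problem is cubic for disks in the plane, the usual windows of spatial scan statistics~\cite{Kul97}.
\item \textbf{Polynomial ranges.} For ranges $\{f\ge0\}$ in $\R^s$ with $s\geq 2$ and $\deg f\le q$, the exponent is $\binom{s+q}{q}-1$. For conics in the plane it is $5$.
\item \textbf{Tukey depth.} Computing the halfspace depth of one point among $n$ points in $\R^s$, $s\ge3$, takes time $n^{s-1-o(1)}$.
\end{itemize}
The first two bounds show that the standard lifting to halfspaces is optimal in the exponent. The third matches the $O(n^{s-1}\log n)$ algorithm of Rousseeuw and Struyf~\cite{RS98}.

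\subsection{Additional Related Work}

\subparagraph{Geometric Lower Bounds.}
Replacing a point by a close red--blue pair is the gadget of~\cite{MP21,MOP26}. Sending a line through holes in parallel walls goes back to Gajentaan and Overmars~\cite{GO95}, and Fischer~\cite{Fis26a} uses any constant number of walls. Our contribution is the arithmetic choice of walls and holes, which lets each wall check a clause. Clique reductions were used earlier to show W[1]-hardness of discrepancy problems with respect to the dimension~\cite{GKWW12}. For algorithms limited to sidedness queries, \cite{MOP26} gives an unconditional $\Omega(n^d)$ bound.

\subparagraph{Residue Encodings and Number Fields.}
Encoding truth assignments by residues is a classical idea of Stockmeyer and Meyer~\cite{SM73}. Williams~\cite{Wil18} and Chen~\cite{Che18} used Chinese remaindering for quadratic lower bounds in slowly growing dimension. Lenstra~\cite{Len86} and Guruswami~\cite{Gur03} used class field towers to obtain residue codes over constant alphabets, and our rings are of the same kind. Such towers also underlie the counterexample to the unit distance conjecture~\cite{Ope26a}, whose techniques Saha, Xu, and Ye~\cite{SXY26} applied to the hardness of furthest pair. Our width reduction is Schuler's~\cite{Sch05}; see~\cite{SST15} for its use with \MaxSat.

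\section{Tight Halfspace Discrepancy Lower Bounds}\label{sec:formal}

\subsection{Rings with Many Small Quotients}

\subsubsection{Preliminaries and Review of Algebraic Number Theory}
Let $[k]=\{1,\dots,k\}$. Let $K\subset\R$ be a totally real number field of degree $k$, with embeddings $\sigma_1,\dots,\sigma_k\colon K\to\R$, one of which is the inclusion. For $x\in K$ put $\|x\|=\max_i|\sigma_i(x)|$. Then
\[
|x|\le\|x\|,\qquad \|x+y\|\le\|x\|+\|y\|,\qquad \|xy\|\le\|x\|\,\|y\|.
\]
An \emph{order} $\cO$ is a subring of finite index in the ring of integers of $K$. The map $(\sigma_1,\dots,\sigma_k)$ turns it into a lattice in $\R^k$ of covolume $\sqrt{\disc\cO}$. We write $\cO_{\le H}=\{x\in\cO:\|x\|\le H\}$.

\begin{fact}\label{fact:count}
For $H\ge1$, the set $\cO_{\le H}$ has at most $(3H)^k$ elements. As real numbers, any two of them differ by at least $(2H)^{-k}$.
\end{fact}
\begin{proof}
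For distinct $x,y\in\cO_{\le H}$, the product $\prod_i\sigma_i(x-y)$ is a non-zero integer. Hence $\|x-y\|\ge1$, and packing unit cubes bounds the number of elements by $(2H+1)^k$. Every factor has absolute value at most $2H$, so $|x-y|\ge(2H)^{-(k-1)}$.
\end{proof}

We use the following standard form of the Golod--Shafarevich theorem~\cite{GS64,Mai96}. The $2$-rank of an abelian group $G$ is the dimension of $G/2G$ over $\mathbb{F}_2$.

\begin{fact}\label{fact:gs}
Let $S$ be a finite set of prime ideals of a number field $K$. Let $\rho$ be the $2$-rank of the class group of $K$ modulo the classes of $S$, and let $\rho'$ be the $2$-rank of the group of $S$-units. If $\rho\ge2+2\sqrt{\rho'+1}$, then $K$ has an infinite Galois pro-$2$ extension that is unramified at all finite and infinite places, and in which every prime of $S$ splits completely.
\end{fact}

From now on, $D$ is the product of the twelve smallest primes congruent to $1$ modulo $4$.

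\begin{lemma}\label{lem:tower}
For every prime $p\equiv1\pmod D$ there are totally real fields $\Q=K_0\subset K_1\subset\dots\subset\R$ such that $K_i$ has degree $2^i$ and discriminant at most $D^{2^i}$, and $p$ splits completely in $K_i$.
\end{lemma}
\begin{proof}
The field $K_1=\Q(\sqrt D)$ has discriminant $D$. By quadratic reciprocity $p$ splits in $K_1$. Let $S$ consist of the two primes above $p$. By genus theory the class group has $2$-rank at least $10$, so $\rho\ge8$. By Dirichlet's unit theorem $\rho'=4$. Thus Fact~\ref{fact:gs} applies.

An infinite pro-$2$ group has an infinite chain of open subgroups, each of index $2$ in the previous one. Let $K_2,K_3,\dots$ be their fixed fields. They are unramified over $K_1$ at all places, so they are totally real and have discriminant $D^{[K_i:K_1]}$.
\end{proof}

A small discriminant makes every residue class contain a small element. For the Euclidean norm this is well known~\cite{BF06}. We include a proof for $\|\cdot\|$.

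\begin{lemma}\label{lem:cover}
Let $\cO$ be an order of degree $k$ with $\disc\cO\le D^k$, and let $\fa\subseteq\cO$ be an ideal of index $I$. Then every point of $\R^k$ is within $\ell_\infty$-distance $64DI^{1/k}$ of the lattice $\fa$. Moreover, $\cO_{\le129D}$ generates $\cO$ as an additive group.
\end{lemma}
\begin{proof}
Put $\lambda=64DI^{1/k}$. The dual lattice $\fa^*=\{\xi\in K:\operatorname{Tr}(\xi\fa)\subseteq\Z\}$ is an $\cO$-module of covolume $1/(I\sqrt{\disc\cO})$. For $0\ne\xi\in\fa^*$, write $\xi_i=\sigma_i(\xi)$. The sublattice $\xi\cO\subseteq\fa^*$ has covolume $\sqrt{\disc\cO}\prod_i|\xi_i|$. Comparing the two covolumes gives
\begin{equation}\label{eq:dual}
\prod_{i=1}^k|\lambda\xi_i|\ \ge\ \frac{\lambda^k}{I\disc\cO}\ \ge\ 64^k .
\end{equation}
Applied to differences, \eqref{eq:dual} shows that each cube $z+[0,1)^k$ with $z\in\Z^k$ contains at most one point of $\lambda\fa^*$.

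Consider $g(y)=\prod_i\max\{0,1-|y_i|/\lambda\}$. Its Fourier transform is
\[
\hat g(\xi)=\lambda^k\prod_{i=1}^k\Big(\frac{\sin\pi\lambda\xi_i}{\pi\lambda\xi_i}\Big)^2 .
\]
For $t\neq0$ we have $(\sin(\pi t)/(\pi t))^2\le|t|^{-1/2}\min\{1,|t|^{-3/2}\}$. Using \eqref{eq:dual} and then summing over the cubes, we get
\[
\sum_{0\ne\xi\in\fa^*}\hat g(\xi)
\le\frac{\lambda^k}{8^k}\sum_{0\ne\xi\in\fa^*}\prod_{i=1}^k\min\{1,|\lambda\xi_i|^{-3/2}\}
\le\frac{\lambda^k}{8^k}\Big(2+2\sum_{j\ge1}j^{-3/2}\Big)^k<\lambda^k=\hat g(0).
\]
Poisson summation now shows that for every $y\in\R^k$,
\[
\sum_{x\in\fa}g(y-x)=\frac1{I\sqrt{\disc\cO}}\sum_{\xi\in\fa^*}\hat g(\xi)\,e^{2\pi \mathrm{i}\langle\xi,y\rangle}>0 .
\]
So some $x\in\fa$ is within distance $\lambda$ of $y$.

For the last claim, take $\fa=\cO$ and any $x\in\cO$. Walk from $0$ to $x$ in $\R^k$ in steps of length at most $1$, and round each intermediate point to a nearest point of $\cO$. Consecutive rounded points differ by at most $128D+1$, and these differences add up to $x$.
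\end{proof}

\subsubsection{Constructing the Rings}
It is essential that the constant in the next lemma does not depend on $p$.

\begin{lemma}\label{lem:ring}
There is an absolute integer constant $C\ge3$ such that the following holds for every fixed prime $p\equiv1\pmod D$. Given a power of two $k$, one can deterministically construct, in time $O(C^k)$, an order $\cO\subset\R$ in a totally real field of degree $k$ and ring homomorphisms $\pi_1,\dots,\pi_k\colon\cO\to\Fp$, each computable in polynomial time, such that:
\begin{enumerate}
\item[(a)] For every fixed integer $H\ge1$, the set $\cO_{\le H}$ can be listed in time $O((CH)^k)$.
\item[(b)] For every $S\subseteq[k]$ and $(c_i)_{i\in S}\in\Fp^S$, there is an $x\in\cO$ with $\|x\|\le Cp^{|S|/k}$ and $\pi_i(x)=c_i$ for all $i\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k=2^J$ and $A=258D$. Call a chain $\Q=K_0\subset\dots\subset K_J\subset\R$ of totally real quadratic extensions a \emph{short tower} if each $K_i$ equals $K_{i-1}(\beta_i)$ for an algebraic integer $\beta_i>0$ with $\beta_i^2\in K_{i-1}$ and $\|\beta_i\|\le A$. We write $z\mapsto\bar z$ for the conjugation of $K_i$ over $K_{i-1}$, so $\bar\beta_i=-\beta_i$. Let $Z_i(H)$ be the set of algebraic integers $z\in K_i$ with $\|z\|\le H$.

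We represent field elements by rational coordinates in the basis of all products of distinct $\beta_i$. The trace form in this basis has integer entries of $O(\log k)$ bits. By Cramer's rule, elements of $Z_i(H)$ have $\poly(k,\log H)$ bits. Arithmetic and numerical approximation take polynomial time. So do the tests for integrality, for total positivity, and for $\|z\|\le H$, since these are conditions on the coefficients and real roots of the characteristic polynomial.

\subparagraph*{Listing Small Integers.}
Every $z\in Z_i(H)$ can be written as
\[
z=\tfrac12(y+y'/\beta_i),\qquad\text{where } y=z+\bar z\ \text{ and }\ y'=\beta_i(z-\bar z)\ \text{ lie in } Z_{i-1}(2AH).
\]
So we list $Z_{i-1}(2AH)$ recursively and test all pairs $(y,y')$. Starting from $Z_J(H)$, Fact~\ref{fact:count} bounds the number of pairs at depth $j\ge1$ by
\[
\big(3(2A)^jH\big)^{2k/2^j}\le(6AH)^k,
\]
because $2j\le2^j$. Hence $Z_J(H)$ can be listed in time $(6AH)^k\poly(k,\log H)$.

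\subparagraph*{The Search.}
A short tower ending in $K_{i-1}$ is extended by choosing $\beta_i^2$. The valid choices are the totally positive elements of $Z_{i-1}(A^2)$ that are not squares of elements of $Z_{i-1}(A)$. Thus there are at most $\prod_{i=1}^J(3A^2)^{2^{i-1}}\le(3A^2)^k$ sequences of choices, and we enumerate all of them.

For each, we compute a basis of the additive group $\cO$ generated by $Z_J(129D)$, using the Hermite normal form. We accept $\cO$ if it has rank $k$, is closed under multiplication, has discriminant at most $D^k$, and satisfies $z^p-z\in p\cO$ for every basis element $z$. The last condition says that the Frobenius map of $\cO/p\cO$ is the identity, which means $\cO/p\cO\cong\Fp^k$. The $k$ projections $\pi_i$ are then found by simultaneously diagonalizing the multiplication maps over $\Fp$. The search takes time $2^{O(k)}$, with an absolute constant in the exponent.

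\subparagraph*{Showing that the Search Succeeds.}
Consider the fields of \Cref{lem:tower}. By \Cref{lem:cover}, the set $Z_i(129D)$ generates the ring of integers of $K_i$, so it contains some $z\notin K_{i-1}$. The choice $\beta_i=|z-\bar z|$ shows that this tower is short. For this tower $\cO$ is the ring of integers of $K_J$, and it passes all tests.

\subparagraph*{Verifying the Two Properties.}
Let $\cO$ be any accepted order. For (a), list $Z_J(H)$ and keep the elements of $\cO$. For (b), the ideal $\fa=\bigcap_{i\in S}\ker\pi_i$ has index $p^{|S|}$. Take any element with the prescribed residues and subtract a nearest point of $\fa$. By \Cref{lem:cover}, the result $x$ satisfies $\|x\|\le64Dp^{|S|/k}$.
\end{proof}

\subsection{Satisfiability Hardness}

\subsubsection{Range Families}
We treat halfspaces, balls, and polynomial ranges together. Let $e_s$ be the last standard basis vector of $\R^s$.

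\begin{definition}\label{def:adm}
A real vector space $\cF$ of polynomials on $\R^s$ is \emph{$d$-admissible} if it has a basis $f_0,f_1,\dots,f_d$ and there is a polynomial curve $\kappa\colon\R\to\R^s$, all with rational coefficients, such that
\begin{enumerate}
\item $f_0(\kappa(t)+ye_s)=y$ for all $t,y\in\R$, and
\item the univariate polynomials $L_j=f_j\circ\kappa$, $j\in[d]$, are linearly independent.
\end{enumerate}
The \emph{ranges} of $\cF$ are the sets $h_f=\{u\in\R^s:f(u)\ge0\}$ for $f\in\cF$.
\end{definition}

\begin{lemma}\label{lem:families}
Let $s\ge2$ and $q\ge1$. The following spaces are $d$-admissible:
\begin{enumerate}
\item the affine functions on $\R^s$, with $d=s$;
\item the span of the affine functions and $u_1^2+\dots+u_s^2$, with $d=s+1$;
\item the polynomials of degree at most $q$ on $\R^s$, with $d=\binom{s+q}{q}-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first two cases take $f_0=u_s$ and $\kappa(t)=(t,t^2,\dots,t^{s-1},0)$. The other basis elements restrict to $1,t,\dots,t^{s-1}$ and, in the second case, to one more polynomial of degree $2s-2>s-1$.

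In the third case take $f_0=u_s-u_1^q$ and $\kappa(t)=(t,t^N,\dots,t^{N^{s-2}},t^q)$, where $N=q^2+1$. Suppose $\deg f\le q$ and $f\circ\kappa=0$. The polynomial $f(u_1,\dots,u_{s-1},u_1^q)$ has degree less than $N$, so the substitution $u_i=t^{N^{i-1}}$ sends its monomials to distinct powers of $t$. It is therefore zero. Hence $f_0$ divides $f$, and $f\in\R f_0$ by comparing degrees. So any extension of $f_0$ to a rational basis works.
\end{proof}

Fix a $d$-admissible space $\cF$. By linear independence, there are integers $\tau_1,\dots,\tau_d$ for which the matrix $(L_j(\tau_i))$ is invertible. After a rational change of the basis $f_1,\dots,f_d$, we may assume that for some integer $\Lambda\ge1$,
\begin{equation}\label{eq:lagrange}
L_j\in\Z[t],\qquad L_j(\tau_j)=\Lambda,\qquad L_j(\tau_i)=0\quad\text{for } i\ne j .
\end{equation}
For $x\in\R^d$ we write $P_x(t)=\sum_{j=1}^d x_jL_j(t)$. Note that $P_x(\tau_j)=\Lambda x_j$.

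\subsubsection{Encoding a Formula}
We allow the constant clauses true and false, so we may assume that no variable occurs twice in a clause. The \emph{width} of a formula is the largest number of literals in a clause. The first step is Schuler's width reduction~\cite{Sch05}.

\begin{lemma}\label{lem:width}
Let $\Phi$ have $m$ variables and $M$ clauses, and let $w\in[m]$. One can list at most $(M+1)^{m/w}$ formulas of width at most $w$, each on the same variables and with $M$ clauses, such that the largest of their optima is $\opt(\Phi)$. This takes time $(M+1)^{m/w}\poly(m,M)$.
\end{lemma}
\begin{proof}
Start with the empty partial assignment. A \emph{step} picks a clause that has at least $w$ literals on unassigned variables, and sets the first $w$ of these literals to false. At most $m/w$ steps are possible, so at most $(M+1)^{m/w}$ partial assignments $\theta$ are reachable. For each, form $\Phi_\theta$ by substituting $\theta$ into $\Phi$ and keeping at most the first $w$ literals of every remaining clause. Deleting literals cannot make a clause true, so $\opt(\Phi_\theta)\le\opt(\Phi)$.

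Fix an optimal assignment, and take steps that agree with it for as long as possible. At the end, every clause either has fewer than $w$ unassigned literals, or has one among its first $w$ that the optimal assignment makes true. For this $\theta$, the truncation changes the value of no clause under the optimal assignment. Hence $\opt(\Phi_\theta)=\opt(\Phi)$.
\end{proof}

The second step turns each clause into a condition on one value of $P_x$.

\begin{lemma}\label{lem:encode}
For every $\eta>0$ there is a $\gamma\in(0,1)$ such that the following holds for all sufficiently large $m$. Let $\Phi$ have $m$ variables, $M\geq1$ clauses, and width at most $\gamma m$. In time $O(M2^{(1/d+\eta)m})$ one can compute an order $\cO\subset\R$ in a totally real field of degree $k\le m$, an integer $H=O(1)$, elements $t_1,\dots,t_M\in\cO_{\le H}$, and sets $X,A_1,\dots,A_M\subseteq\cO_{\le H}$ such that:
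\begin{enumerate}
\item[(i)] $\Lambda X\subseteq\cO_{\le H}$, and $P_x(t_\ell)\in\cO_{\le H}$ for all $x\in X^d$ and $\ell\in[M]$;
\item[(ii)] $(3H)^k\le2^{(1/d+\eta)m}$ and $(3H)^k\le|X|^2$;
\item[(iii)] $\opt(\Phi)=\max_{x\in X^d}|\{\ell\in[M]:P_x(t_\ell)\in A_\ell\}|$.
\end{enumerate}
The hidden constants depend only on $\cF$ and $\eta$.
\end{lemma}
\begin{proof}
Let $C$ be the constant of \Cref{lem:ring}. Choose an integer $C_1\ge\Lambda$ such that $\sum_j\|L_j(t)\|\le C_1$ whenever $\|t\|\le2C$. Since $\|\cdot\|$ is subadditive and submultiplicative, $C_1$ can be chosen to depend only on $\cF$. Put $C_2=3C^2C_1$.

\subparagraph*{The Parameters.}
Choose an integer $b_0$ so large that
\[
(4C_2)^{1/b_0}\le2^{\eta/2},\qquad C_2\le2^{b_0/d},\qquad \Lambda<2^{b_0},
\]
and that $[2^b,2^{b+1}]$ contains a prime congruent to $1$ modulo $D$ for every $b\ge b_0$. The prime number theorem for arithmetic progressions guarantees the last condition. Set $\gamma=1/(2b_0(2b_0+1))$.

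Given $m$, let $k$ be the power of two with $b_0\le m/k<2b_0$, and let $b=\lceil m/k\rceil\le2b_0$. Take a prime $p\equiv1\pmod D$ in $[2^b,2^{b+1}]$. Only finitely many primes arise in this way. For large $m$ we have
\begin{equation}\label{eq:params}
p^k\le2^{m+2k},\qquad p^{\gamma m/k}\le2,\qquad p^{1/k}\le2 .
\end{equation}
Construct $\cO$ and $\pi_1,\dots,\pi_k$ by \Cref{lem:ring}, and set
\[
H_0=\lceil2Cp^{1/d}\rceil,\qquad X=\cO_{\le H_0},\qquad H=C_1H_0 .
\]

\subparagraph*{Encoding the Assignments.}
Split the variables into $k$ blocks of size at most $b$. For each $i\in[k]$, fix a surjection $\dec_i$ from $\Fp$ onto the assignments of block $i$. Partition $[k]$ into groups $G_1,\dots,G_d$ of size at most $k/d+1$. We say that $x\in X^d$ \emph{encodes} the assignment whose $i$-th block is $\dec_i(\pi_i(x_j))$, where $i\in G_j$.

By \eqref{eq:params} we have $Cp^{|G_j|/k}\le H_0$. So by \Cref{lem:ring}(b), the map $(\pi_i)_{i\in G_j}$ sends $X$ onto $\Fp^{G_j}$ for each $j$. Consequently every assignment is encoded by some $x\in X^d$. Considering a largest group also gives $|X|\ge p^{k/d}$.

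\subparagraph*{Encoding the Clauses.}
Let $S_\ell\subseteq[k]$ be the set of blocks that clause $\ell$ touches, so $|S_\ell|\le\gamma m$. By \Cref{lem:ring}(b) and \eqref{eq:params}, there is a $t_\ell\in\cO_{\le2C}$ with
\[
\pi_i(t_\ell)=\tau_j\bmod p\qquad\text{for all } j\in[d]\text{ and } i\in S_\ell\cap G_j .
\]
We find it by listing $\cO_{\le2C}$. Property (i) follows from the choice of $C_1$.

The polynomials $L_j$ have integer coefficients and $\pi_i$ is a ring homomorphism. Thus for $x\in X^d$ and $i\in S_\ell\cap G_j$, \eqref{eq:lagrange} gives
\begin{equation}\label{eq:read}
\pi_i(P_x(t_\ell))=\sum_{j'=1}^d\pi_i(x_{j'})\,L_{j'}(\tau_j)=\Lambda\,\pi_i(x_j)\qquad\text{in }\Fp .
\end{equation}
Since $\Lambda<p$, it is invertible in $\Fp$. Let $A_\ell$ be the set of all $z\in\cO_{\le H}$ for which the block assignments $\dec_i(\Lambda^{-1}\pi_i(z))$, $i\in S_\ell$, satisfy clause $\ell$. By (i) and \eqref{eq:read}, we have $P_x(t_\ell)\in A_\ell$ exactly when the assignment encoded by $x$ satisfies clause $\ell$. This proves (iii).

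\subparagraph*{Size and Running Time.}
We have $3H\le CH\le C_2p^{1/d}$. By \eqref{eq:params} and $k\le m/b_0$,
\[
(CH)^k\le(4C_2)^k\,2^{m/d}\le2^{(1/d+\eta/2)m}.
\]
Also $C_2\le p^{1/d}$, so $(3H)^k\le p^{2k/d}\le|X|^2$. This proves (ii). By \Cref{lem:ring}, the computation takes time $M(CH)^k\poly(m)$.
\end{proof}

\subsubsection{Main Problem Reduction}
We say that an algorithm \emph{$\eps$-maximizes over $\cF$} if, with probability at least $2/3$, it returns a number between $\phi^*-\eps n$ and $\phi^*$, where $\phi^*=\max_{f\in\cF}\phi(h_f)$. An algorithm that returns a near-optimal range yields such a number after one scan of the input.

\begin{theorem}\label{thm:main}
Let $\cF$ be $d$-admissible, let $\alpha\in(0,1]$ be rational, and let $a\ge1$. Suppose that some algorithm $n^{-\alpha}$-maximizes over $\cF$ in time $O(n^a)$. Then for every $\eta>0$, \MaxSat can be solved with bounded error in time
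\[
2^{(a/(\alpha d)+\eta)m}M^{O(1)} .
\]
It suffices that the algorithm works when $|R|=|B|$ and all coordinates are fractions with a common denominator, where numerators and denominator have absolute value $O(n^5)$.
\end{theorem}

\begin{proof}
Let $\eta'=\alpha\eta/(2a)$, and let $\gamma$ be given by \Cref{lem:encode} for $\eta'$. We may assume that $m$ is large. We first treat a formula $\Phi$ of width at most $\gamma m$, and apply \Cref{lem:encode} to it. Put $Y=H+1$.

\subparagraph*{Local Coordinates.}
A \emph{site} is a pair $(t,y)\in\R^2$ with $|t|\le\max\{H,|\tau_1|,\dots,|\tau_d|\}$ and $|y|\le Y$. For a scale $\nu\in(0,1]$, a point $u\in\R^s$ \emph{represents} this site if
\[
\|u-(\kappa(t)+\nu ye_s)\|_\infty\le\nu^2 .
\]
All such points lie in a bounded region, on which $f_0,\dots,f_d$ are Lipschitz. By \Cref{def:adm}, we get $f_0(u)/\nu=y+O(\nu)$ and $f_j(u)=L_j(t)+O(\nu)$ for $j\in[d]$.

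Write an arbitrary $f\in\cF$ as $f=\sum_{j=1}^dv_jf_j-v_0f_0/\nu$. Put $P_v=\sum_{j=1}^dv_jL_j$ and $V=\max_{0\le j\le d}|v_j|$. Then there is an integer constant $E\ge1$, independent of $\nu$, such that
\begin{equation}\label{eq:local}
|f(u)-(P_v(t)-v_0y)|\le E\nu V\qquad\text{and}\qquad\sum_{j=1}^d|L_j(t)|\le E
\end{equation}
whenever $u$ represents the site $(t,y)$. We now fix
\[
\delta=\frac{(2H)^{-k}}{5E},\qquad \nu=\frac{\delta}{4EY}.
\]
By Fact~\ref{fact:count}, distinct elements of $\cO_{\le H}$ differ by at least $5E\delta$.

\subparagraph*{The Construction.}
A \emph{window} at $(t,z)$ consists of a red point representing $(t,z-\delta)$ and a blue point representing $(t,z+\delta)$. The instance has three parts.
\begin{itemize}
\item \emph{Clauses.} For each $\ell\in[M]$ and $z\in A_\ell$, there is one window at $(t_\ell,z)$.
\item \emph{Anchors.} For each $j\in[d]$ and $z\in\Lambda X$, there are $M+1$ windows at $(\tau_j,z)$.
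\item \emph{Guards.} Let $W$ be one more than the total number of windows. For each $j\in[d]$, there is a group of $W$ red points representing $(\tau_j,-Y)$ and a group of $W$ blue points representing $(\tau_j,Y)$.
\end{itemize}
The two colors have equally many points. By Fact~\ref{fact:count} and \Cref{lem:encode}(ii), the total number $n_1$ of points satisfies
\[
|X|\le n_1=O\big(M2^{(1/d+\eta')m}\big).
\]
Put $T=dW+d(M+1)$. We claim that for every choice of representing points, counted with multiplicity,
\begin{equation}\label{eq:claim}
\max_{f\in\cF}\phi(h_f)=T+\opt(\Phi).
\end{equation}

Call $f$ \emph{normalized} if $v_0=1$ and $V\le2Y$. For such $f$, \eqref{eq:local} shows that $f(u)$ is within $\delta/2$ of $P_v(t)-y$. In particular, $f$ is larger at the red point of a window than at its blue point. So for normalized $f$, a window at $(t,z)$ has the following properties:
\begin{enumerate}
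\item[(W1)] it contributes $0$ or $1$ to $\phi(h_f)$;
\item[(W2)] it contributes $1$ if $P_v(t)=z$;
\item[(W3)] it contributes $1$ only if $|P_v(t)-z|\le2\delta$.
\end{enumerate}

\subparagraph*{From an Assignment to a Range.}
Let $x\in X^d$ attain the maximum in \Cref{lem:encode}(iii). Set $v_0=1$ and $v_j=x_j$ for $j\in[d]$. Since $|x_j|\le H$, this $f$ is normalized. As $|P_x(\tau_j)|\le H=Y-1$, the range $h_f$ contains all red guards and no blue guard, which contributes $dW$. By (W1) and (W2), the anchors contribute at least $d(M+1)$ and the clauses at least $\opt(\Phi)$. Hence $\phi(h_f)\ge T+\opt(\Phi)$. Note that $f$ does not depend on the choice of representing points.

\subparagraph*{From a Range to an Assignment.}
Suppose that $\phi(h_f)\ge T$. If some group of guards were entirely misclassified, the guards would contribute at most $(d-1)W$ and the windows less than $W$. This is impossible. So for each $j$ there is a red guard at $\tau_j$ with $f\ge0$ and a blue guard at $\tau_j$ with $f<0$. Thus $V>0$, and \eqref{eq:local} together with $E\nu\le1/2$ gives
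\[
|v_j|\le|P_v(\tau_j)|\le v_0Y+V/2\qquad\text{for all } j\in[d].
\]
The right-hand side is non-negative, which excludes $v_0=-V$. So either $v_0=V$, or $V=|v_j|$ for some $j\in[d]$. In both cases $V\le2Yv_0$. After dividing $f$ by $v_0>0$, we may assume that $f$ is normalized.

Distinct elements of $\cO_{\le H}$ are more than $4\delta$ apart. By (W3), the contributing windows of one clause or one anchor therefore share the same $z$. So each clause contributes at most $1$, and each anchor at most $M+1$. If some anchor contributed nothing, we would have $\phi(h_f)\le dW+(d-1)(M+1)+M<T$. Hence for every $j$ there is an $x_j\in X$ with $|\Lambda v_j-\Lambda x_j|\le2\delta$.

Now suppose that clause $\ell$ contributes through its window at $(t_\ell,z)$. By \eqref{eq:local} and (W3),
\[
|P_x(t_\ell)-z|\le|P_x(t_\ell)-P_v(t_\ell)|+|P_v(t_\ell)-z|\le2E\delta+2\delta<5E\delta .
\]
Both $P_x(t_\ell)$ and $z$ lie in $\cO_{\le H}$, so $P_x(t_\ell)=z\in A_\ell$. By \Cref{lem:encode}(iii), at most $\opt(\Phi)$ clauses contribute. This proves \eqref{eq:claim}.

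\subparagraph*{Allowing Error $\eps$.}
Let $r$ be the least integer with $(rn_1)^\alpha>n_1$, and take $r$ copies of the construction. They have $n=rn_1\le2n_1^{1/\alpha}$ points in total. The upper bound in \eqref{eq:claim} holds for each copy, and one $f$ attains it for all copies at once. So the optimum is $r(T+\opt(\Phi))$. For $\eps=n^{-\alpha}$ we have $\eps n<r$. Any correct answer $\hat\phi$ of the assumed algorithm thus satisfies
\[
\opt(\Phi)=\lceil\hat\phi/r\rceil-T .
\]

\subparagraph*{Choosing the Coordinates.}
Let $Q=\lceil2n/\nu^2\rceil$. For the $i$-th point, with site $(t,y)$, compute a point of $Q^{-1}\Z^s$ within $\ell_\infty$-distance $1/Q$ of $\kappa(t)+\nu ye_s$. Then increase its first numerator by less than $n$ so that it becomes congruent to $i$ modulo $n$. The resulting points are distinct, and each represents its site. By \Cref{lem:encode}(ii),
\[
Q=O\big(n(2H)^{2k}\big)=O(n|X|^4)=O(n^5).
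\]
The points lie in a bounded region, so the numerators are $O(Q)$. Each point is computed in time $\poly(m,\log n)$.

\subparagraph*{Final Reduction.}
Given a formula of arbitrary width, apply \Cref{lem:width} with $w=\lfloor\gamma m\rfloor\ge\gamma m/2$. This yields at most $(M+1)^{2/\gamma}$ formulas of width at most $\gamma m$. We solve each as above and return the largest optimum. To make all answers correct with probability $2/3$, we take the median of $O(\log(M+1))$ runs for each. The total time is
\[
M^{O(1)}\,2^{(1/d+\eta')am/\alpha}\poly(m)=M^{O(1)}\,2^{(a/(\alpha d)+\eta/2)m}\poly(m),
\]
which is within the claimed bound.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:tight}
Assume \Cref{con:max}. Let $s\ge2$, and consider maximizing $\phi$ over one of the following families in $\R^s$:
\begin{itemize}
\item halfspaces, with $d=s$;
\item closed balls, with $d=s+1$;
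\item sets $\{f\ge0\}$ with $\deg f\le q$, for a fixed $q\geq1$, with $d=\binom{s+q}{q}-1$.
\end{itemize}
For every $c>0$, the exact problem has no $O(n^{d-c})$ algorithm. For every $c>0$ and every rational $\alpha\in(1/d,1]$, the problem with additive error $\eps n$, where $\eps=n^{-\alpha}$, has no $O(n+1/\eps^{d-c})$ algorithm. This holds for randomized algorithms, for $|R|=|B|$, and for integer coordinates of absolute value $O(n^5)$.
\end{corollary}
\begin{proof}
An exact algorithm also solves the case $\alpha=1$. So any of the excluded algorithms runs in time $O(n^a)$ with $a=\max\{1,\alpha(d-c)\}<\alpha d$. The three families are invariant under scaling, so we may clear the common denominator. For halfspaces and polynomial ranges, \Cref{lem:families} and \Cref{thm:main} with small $\eta$ now contradict \Cref{con:max}.

For balls, let $\cF$ be the second space of \Cref{lem:families}. On a finite point set, its ranges cut out the same subsets as closed balls and their complements. Since $|R|=|B|$, we have $\phi_{R,B}(\R^s\setminus h)=\phi_{B,R}(h)$. So we can $\eps$-maximize over $\cF$ by running the algorithm for balls with both colorings, after reducing its error probability, and taking the larger value. The same contradiction follows.
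\end{proof}

\begin{corollary}\label{cor:more}
Assume \Cref{con:max}, and let $d\ge2$ and $0<c\le1$.
\begin{enumerate}
\item No proper agnostic learner for halfspaces in $\R^d$ achieves excess error $\eps$, with probability $2/3$ on every distribution, in time $O(1/\eps^{d-c})$.
\item The Tukey depth of a point among $n$ points in $\R^{d+1}$ cannot be computed in time $O(n^{d-c})$.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first claim, run the learner with $\eps=1/(2n)$ on the uniform distribution over the labeled input points. Its output is an optimal halfspace, contradicting \Cref{cor:tight}.

For the second, map each blue point $u$ to $(u,1)$ and each red point $u$ to $-(u,1)$. The Tukey depth of the origin is the least number of these points in a closed halfspace whose boundary contains the origin. Such a halfspace corresponds to a non-zero affine function $f$ on $\R^d$, and the number of points in it is
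\[
|\{u\in B:f(u)\ge0\}|+|\{u\in R:f(u)\le0\}|\ \ge\ |R|-\phi(h_f).
\]
Adding a small positive constant to $f$ gives equality and does not change $\phi(h_f)$. So the depth is $|R|-\max_f\phi(h_f)$, and \Cref{thm:main} applies with $\alpha=1$.
\end{proof}

The last consequence does not use \Cref{con:max}. The $k$-Clique hypothesis states that for every fixed $k\geq3$, detecting a $k$-clique in a graph with $N$ vertices takes randomized time $N^{\omega k/3-o(1)}$.

\begin{corollary}\label{cor:clique}
Suppose that \MaxH in $\R^d$ can be solved in time $O(n^a)$, where $a\geq1$. Then for every $\eta>0$ there is a constant $C'$ such that, for all fixed $k>g\ge2$, a $k$-clique in a $g$-uniform hypergraph with $N$ vertices can be detected in time $O(N^{(a/d+\eta)k+C'g})$. In particular, the $k$-Clique hypothesis implies $a\ge\omega d/3$.
\end{corollary}
\begin{proof}
Add isolated vertices until $N$ is a power of two, and describe a $k$-tuple of vertices by $m=k\log_2N$ variables. For every choice of $g$ positions and every $g$-tuple of vertices that does not form an edge, add a clause that forbids this tuple in these positions. The formula has at most $k^gN^g$ clauses, and it is satisfiable exactly when a $k$-clique exists. Apply \Cref{thm:main} with $\alpha=1$, noting that the exponent of $M$ there depends on neither $k$ nor $g$. For the last claim take $g=2$, let $k\to\infty$, and then let $\eta\to0$.
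\end{proof}

\end{document}
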